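\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[definition]{Example}

\newcommand{\Mod}{{\rm Mod}\mbox{-}}
\newcommand{\fmod}{{\rm mod}\mbox{-}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\ppd}{{\rm ppd}}
\newcommand{\pgd}{{\rm pgd}}
\newcommand{\pd}{{\rm pd}}
\newcommand{\C}{{\cal C}}
\newcommand{\D}{{\cal D}}
\newcommand{\m}{{\mathfrak m}}

\begin{document}

\title{Pure global dimension and representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a finite-dimensional algebra over an algebraically closed field of cardinality $\aleph_t$. We show that the pure global dimension of $R$ is $0$, $\min(2,t+1)$ or $t+1$, according as $R$ is of finite, tame infinite or wild representation type. So, when $t\geq 2$, an algebra is tame exactly if its pure global dimension is at most $2$.

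For tame $R$ we also determine the definable subcategories in which the value $2$ is attained. This is applied to strictly atomic modules and to modules of irrational slope over tubular algebras.
\end{abstract}

\tableofcontents

\section{Introduction}

The pure-projective modules over a finite-dimensional algebra $R$ are the direct sums of finite-dimensional modules. The pure global dimension, $\pgd(R)$, is the least $n$ such that every module has a pure-exact resolution of length $n$ by such modules. It is $0$ exactly when $R$ has finite representation type \cite{Aus76}, \cite{RT}, and it is at most $t+1$ when the ground field has cardinality $\aleph_t$ \cite{KS}, \cite{GJ}.

In 1982 Baer, Brune and Lenzing found that, over large fields, this invariant can also tell tame from wild. Over an uncountable algebraically closed field it equals $2$ for tame hereditary algebras of infinite type \cite{BBL}. It equals $t+1$ for wild hereditary algebras and for various other classes of wild algebras \cite{BL}. An account is in \cite[Chpt.~11]{JL}. These results raise the question of whether pure global dimension detects representation type for all algebras. The main difficulty is the tame case. For tame hereditary algebras there is a detailed structure theory of infinite-dimensional modules (see \cite{AHK} for a recent treatment), but nothing comparable is available in general. The bound given by Krull--Gabriel dimension \cite[Chpt.~11]{JL} says nothing about tubular or non-domestic string algebras, for which that dimension is undefined. We know of no earlier bound, independent of the field, which covers all tame algebras.

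Here we answer the question. We prove, \ref{main}, that for every finite-dimensional algebra $R$ over an algebraically closed field of cardinality $\aleph_t$,
\[
\pgd(R)=\begin{cases} 0 & \text{if $R$ is of finite type,}\\ \min(2,t+1) & \text{if $R$ is tame, of infinite type,}\\ t+1 & \text{if $R$ is wild,}\end{cases}
\]
where $t+1$ is read as $\infty$ if $t$ is infinite.

Our starting point is Prest's paper \cite{PreAt}. He shows that each object of a definable category has a pure presentation by strictly atomic modules. For modules of irrational slope over a tubular algebra, the two terms of such a presentation lie in the additive closure of a single tilting module (see also \cite{AK}). Strictly atomic modules of countable dimension are relatively pure-projective, but large ones need not be, and pure-projective dimension measures the discrepancy. We show, \ref{defble}, that over a tame algebra the generic modules are the only obstruction: in a definable subcategory without generic modules, every module has pure-projective dimension at most $1$, whatever the size of the field. It follows, \ref{atomic}, that in every such subcategory there are pure presentations by direct sums of countable-dimensional strictly atomic modules.

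\vspace{4pt}

The paper is arranged as follows. Section \ref{secrel} deals with purity relative to a countable set $\C$ of finite-dimensional modules; there, \ref{reldim}, a bound on the relative dimension of all modules is reduced to a condition on finite-dimensional ones. In Section \ref{sectame} we use Crawley-Boevey's description of tame algebras to choose $\C$ so that this condition holds. We show that a module which is not a direct limit of modules from $\C$ has a pure submodule of a very special kind, \ref{puresub}, and the upper bound \ref{upper} follows. In Section \ref{secfam} we show, \ref{lower}, that the generic member of an $n$-parameter family of indecomposables has pure-projective dimension greater than $n$ if the field is large enough. As in \cite{BL}, the lower bound comes from Osofsky's work \cite{Oso} on polynomial rings. The new point is a transfer argument which assumes nothing about the morphisms between members of the family. Section \ref{secmain} has the main theorem, its extension to perfect fields and an application to stable module categories. Definable subcategories are treated in Section \ref{secdef}. The standard facts which we use are listed in Section \ref{secback}.

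\section{Background}

Except in \ref{perfect}, $k$ is an algebraically closed field, $|k|=\aleph_t$, and $R$ is a finite-dimensional $k$-algebra. We write $\Mod R$ for the category of right modules, $\fmod R$ for that of the finite-dimensional ones, and $(-)^\ast$ for $\Hom_k(-,k)$. ``Countable'' includes finite, and ``tame'' includes finite type. Pure-projective dimension is denoted by $\ppd$ and projective dimension by $\pd$. Our general reference for purity is \cite{PreNBK}.

Let $A$ be a commutative $k$-algebra. A {\bf family} over $A$ is a nonzero $A$-$R$-bimodule $X$, with $k$ acting centrally, which is free of finite rank over $A$. It gives a functor $\Phi=-\otimes_AX:\Mod A\to\Mod R$ which is faithful and exact and which commutes with products and direct limits.

\section{Purity relative to a subcategory}\label{secrel}

In the first two lemmas ${\cal G}$ is a locally finitely presented Grothendieck category, ${\cal E}$ is its subcategory of finitely presented objects, and $\C$ is a full additive subcategory of ${\cal E}$. For $M\in{\cal G}$ we denote the restrictions of $\Hom(-,M)$ to ${\cal E}$ and to $\C$ by $H_M$ and $H_M^\C$. Recall that $\ppd(M)=\pd(H_M)$.

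\begin{lemma}\label{induce} If $M\in\varinjlim\C$, then $H_M^\C$ is flat and $\ppd(M)=\pd(H^\C_M)$.
\end{lemma}
\begin{proof} The module $H_M^\C$ is a direct limit of representable modules, so it is flat. Let $L=-\otimes_\C{\cal E}$ be the left adjoint of restriction. It commutes with colimits and takes $H_C^\C$ to $H_C$ for $C\in\C$. Hence $LH_M^\C=H_M$, and the restriction of $LF$ to $\C$ is $F$ for every $\C$-module $F$.

Let $P_\bullet$ be a projective resolution of $H^\C_M$, with syzygies $\Omega^m$. By flatness, $LP_\bullet$ is a projective resolution of $H_M$, with syzygies $L\Omega^m$. If $P_m\to\Omega^m$ splits then so does $LP_m\to L\Omega^m$, and the converse follows on restricting to $\C$.
\end{proof}

\begin{lemma}\label{transfer} Let $\Psi:{\cal G}\to{\cal G}'$ be an additive functor between locally finitely presented Grothendieck categories. If $\Psi$ commutes with direct limits and preserves finitely presented objects, then $\ppd(\Psi M)\leq\ppd(M)$ for all $M$.
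\end{lemma}
\begin{proof} The functor preserves pure-projective objects. It also preserves pure-exact sequences, since these are the direct limits of split exact sequences.
\end{proof}

Now take ${\cal G}=\Mod R$. We call $\C$ {\bf countable} if it has countably many objects up to isomorphism. A submodule $M'\leq M$ is {\bf $\C$-pure} if every morphism from an object of $\C$ to $M/M'$ lifts to $M$.

\begin{lemma}\label{filt} Let $\C$ be countable and let $M\in\Mod R$.

\noindent (a) Each countable subset of $M$ lies in a $\C$-pure submodule of countable dimension.

\noindent (b) $M$ is the union of a continuous well-ordered chain $(M_\alpha)_\alpha$ of $\C$-pure submodules, with $M_0=0$ and each $M_{\alpha+1}/M_\alpha$ of countable dimension.
\end{lemma}
\begin{proof} (a) Let $C\in\C$ be presented by a matrix $\Theta$, so that $\Hom(C,N)=\{\overline{n}\in N^b:\overline{n}\Theta=0\}$. Then all morphisms $C\to M/M'$ lift exactly if
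\[ M^b\Theta\cap (M')^a=(M')^b\Theta, \]
where $a$ is the number of columns of $\Theta$. If $M'$ has countable dimension then so has the vector space on the left. For each $C$, choose a basis of that space and adjoin to $M'$ a preimage in $M^b$ of each basis vector. Repeat this $\omega$ times and take the union.

(b) Suppose that $M_\alpha\neq M$ is $\C$-pure. Use (a) to choose a nonzero $\C$-pure submodule $M_{\alpha+1}/M_\alpha$ of $M/M_\alpha$ of countable dimension. Lifting in two steps shows that $M_{\alpha+1}$ is $\C$-pure in $M$. At a limit ordinal $\delta$ take the union. It is $\C$-pure because $M/M_\delta=\varinjlim_{\alpha<\delta} M/M_\alpha$ and the objects of $\C$ are finitely presented.
\end{proof}

\begin{prop}\label{reldim} Let $\C$ be countable. Suppose that $H_V^\C$ has flat dimension at most $d$ for each $V\in\fmod R$. Then $\pd(H_M^\C)\leq d+1$ for each $M\in\Mod R$. In particular $\ppd(M)\leq d+1$ if $M\in\varinjlim\C$.
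\end{prop}
\begin{proof} Taking direct limits, we see that $H_N^\C$ has flat dimension at most $d$ for every module $N$.

Suppose that $N$ has countable dimension. Then the $\C$-module $H_N^\C$ has countable total dimension over $k$, as has each representable $\C$-module. So $H_N^\C$ has a resolution by countably generated projectives. Its $d$-th syzygy is flat and countably presented, hence of projective dimension at most $1$. Thus $\pd(H_N^\C)\leq d+1$.

For general $M$ take a chain as in \ref{filt}(b). The $H^\C_{M_\alpha}$ form a continuous filtration of $H_M^\C$ and, by $\C$-purity, its factors are the modules $H^\C_{M_{\alpha+1}/M_\alpha}$. Auslander's lemma gives the first statement and \ref{induce} gives the second.
\end{proof}

\section{Tame algebras}\label{sectame}

In this section $R$ is tame. Tameness will be used only through the following theorem, which builds on \cite{CB88}.

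\begin{theorem}\label{CB} {\rm (Crawley-Boevey \cite{CB91}, see the introduction and \S 5 there)} Up to isomorphism $R$ has only countably many generic modules $G_i$ $(i\in I)$. There are families $X_i$ over algebras $A_i=k[x]_{f_i}$, $0\neq f_i\in k[x]$, such that:

\noindent (a) $G_i\simeq k(x)\otimes_{A_i}X_i$;

\noindent (b) on finite-dimensional $A_i$-modules the functor $-\otimes_{A_i}X_i$ preserves indecomposability and almost split sequences;

\noindent (c) for each $d$, all but finitely many indecomposable $R$-modules of dimension $d$ are isomorphic to $X_i/(x-\lambda)^nX_i$ for some $i$, $\lambda$ and $n$.
\end{theorem}

\subsection{Tubes}

Fix $i$ and $\lambda\in k$ with $f_i(\lambda)\neq 0$. Write $A=A_i$, $X=X_i$, $p=x-\lambda$ and
\[ V_n=\Phi(A/p^nA)=X/p^nX\qquad(n\geq 0). \]
Let $\iota:V_n\to V_{n+1}$ be induced by multiplication by $p$, and let $\pi:V_{n+1}\to V_n$ be the projection. Then $\iota\pi=\pi\iota$ on each $V_n$ with $n\geq1$. By \ref{CB}(b) these modules are indecomposable and we have almost split sequences
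\[ 0\to V_n\xrightarrow{(\pi,\,\iota)}V_{n-1}\oplus V_{n+1}\xrightarrow{(\iota,\,-\pi)}V_n\to 0. \]
So the $V_n$ with $n\geq 1$ form a component of the Auslander--Reiten quiver, the {\bf tube} ${\cal T}(i,\lambda)$. Set $V_\infty=\varinjlim(V_n,\iota)$ and $\widehat X=\varprojlim(V_n,\pi)=\widehat A\otimes_AX$, where $\widehat A$ is the $p$-adic completion of $A$.

The next two lemmas are forms of the familiar factorisation properties of tubes (compare \cite{Kra}, \cite{BDZZ}). We include proofs because the tube need not be standard.

\begin{lemma}\label{into} Let $U\in\fmod R$ be indecomposable and let $g:U\to V_n$ with $1\leq n<\infty$.

\noindent (a) If $U$ is not in ${\cal T}(i,\lambda)$, then $g$ factors through $\widehat X\to V_n$.

\noindent (b) If $U=V_m$, then $g=\Phi(r)+g'$, where $r:A/p^mA\to A/p^nA$ is $A$-linear and $g'$ factors through $\widehat X\to V_n$.
\end{lemma}
\begin{proof} In case (b) let $E_n\leq\Hom(U,V_n)$ be the space of all maps $\Phi(r)$; in case (a) let $E_n=0$. We first show by induction on $n\geq 0$ that
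\[ \Hom(U,V_n)=E_n+\pi\Hom(U,V_{n+1}). \]
Take $g:U\to V_n$ with $n\geq1$. If $U=V_n$ we subtract a scalar to make $g$ non-invertible. So we may suppose that $g$ is not a split epimorphism, and then $g=\iota b+\pi a$ for some $b:U\to V_{n-1}$ and $a:U\to V_{n+1}$. By induction $b=e+\pi b'$ with $e\in E_{n-1}$. Hence $g=\iota e+\pi(\iota b'+a)$, as required.

Since $\pi E_{n+1}\leq E_n$, it follows that $\Hom(U,V_n)=E_n+\pi^j\Hom(U,V_{n+j})$ for all $j$. The spaces $\Hom(U,V_l)$ are finite-dimensional. So, for large $j$, the second summand is the image of $\varprojlim_l\Hom(U,V_l)=\Hom(U,\widehat X)$.
\end{proof}

\begin{lemma}\label{outof} Let $N\in\Mod R$ have no direct summand in ${\cal T}(i,\lambda)$. Then every morphism $g:V_n\to N$ extends along $\iota:V_n\to V_{n+1}$.
\end{lemma}
\begin{proof} We use induction on $n$, the case $n=0$ being trivial. The module $N$ is the directed union of its finite-dimensional submodules $N'\geq gV_n$. If all the maps $V_n\to N'$ were split monomorphisms then $g$ would be a pure embedding, and hence split, since $V_n$ is pure-injective. So one of them is not, and therefore $g=b\pi+a\iota$ for some $b:V_{n-1}\to N$ and $a:V_{n+1}\to N$. By induction $b=b'\iota$, and so $g=(b'\pi+a)\iota$.
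\end{proof}

\subsection{The upper bound}

\begin{definition} A {\bf core} is a subcategory $\C$ of $\fmod R$ which is the additive closure of countably many Auslander--Reiten components, and is such that

\noindent (i) $X_i\in\varinjlim\C$ for each $i\in I$;

\noindent (ii) each indecomposable module in $\fmod R$ lies in $\C$ or in one of the tubes ${\cal T}(i,\lambda)$.

\noindent The tubes ${\cal T}(i,\lambda)$ which are not contained in $\C$, and so are disjoint from it, are the {\bf outer} tubes.
\end{definition}

Components are countable, so a core is countable. Moreover every countable set of finite-dimensional modules lies in a core. To see this, write each $X_i$ as the union of a sequence of finite-dimensional submodules. Add these submodules to the given set, together with the countably many exceptions in \ref{CB}(c). Then take all components which contain a summand of one of these modules.

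Fix a core $\C$ and let ${\cal I}$ be the ideal of morphisms which factor through an object of $\C$. Since $\widehat A$ is flat over $A$, the module $\widehat X$ is a direct limit of finite direct sums of copies of $X$. Hence $\widehat X\in\varinjlim\C$, and every morphism from a finite-dimensional module which factors through $\widehat X$ is in ${\cal I}$.

\begin{prop}\label{limC} If $M\in\varinjlim\C$ then $\ppd(M)\leq 2$.
\end{prop}
\begin{proof} By \ref{reldim} it is enough to show that $H_V^\C$ has flat dimension at most $1$ for each indecomposable $V\in\fmod R$. If $V\in\C$ then $H_V^\C$ is projective. Otherwise $V=V_n$ lies in an outer tube, and we have the exact sequence
\[ 0\to\widehat X\xrightarrow{p^n}\widehat X\to V_n\to 0. \]
By \ref{into}(a) it induces an exact sequence $0\to H^\C_{\widehat X}\to H^\C_{\widehat X}\to H^\C_{V_n}\to 0$, and $H^\C_{\widehat X}$ is flat.
\end{proof}

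\begin{prop}\label{puresub} If $M\notin\varinjlim\C$ then, for some outer tube and some $n$ with $1\leq n\leq\infty$, the module $V_n$ embeds purely in $M$.
\end{prop}
\begin{proof} Some morphism from a finite-dimensional indecomposable module to $M$ is not in ${\cal I}$. Its domain lies in an outer tube, which we now fix. We may suppose that $M$ has no direct summand in this tube. Applying \ref{outof} to objects of $\C$, we obtain:

\vspace{4pt}
\noindent $(\dagger)$ a morphism in ${\cal I}$ with domain $V_m$ extends, for every finite $l\geq m$, to a morphism in ${\cal I}$ with domain $V_l$.
\vspace{4pt}

Take $g:V_n\to M$ outside ${\cal I}$, with $n$ minimal. We claim that $n=1$. If not, then $g\iota^{n-1}:V_1\to M$ is in ${\cal I}$, so by $(\dagger)$ it extends to some $g':V_n\to M$ in ${\cal I}$. The difference $g-g'$ factors through the cokernel $V_{n-1}$ of $\iota^{n-1}$, so it too is in ${\cal I}$. This is a contradiction.

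By \ref{outof} the map $g:V_1\to M$ extends to $g_\infty:V_\infty\to M$. We show that $g_\infty$ is a pure embedding. Let $m$ be finite, let $Z\leq M$ be a finite-dimensional submodule containing $g_\infty V_m$, and let $u:V_m\to Z$ be the induced map. It is enough to find $w:Z\to V_\infty$ such that $wu$ is the canonical inclusion. For, if $\overline a$ is a tuple from $V_m$ and $g_\infty\overline a$ satisfies a pp formula in $M$, then it does so in some such $Z$, and applying $w$ shows that $\overline a$ satisfies the formula in $V_\infty$.

Since $g\notin{\cal I}$, there is an indecomposable summand $Z'$ of $Z$ such that the component $u':V_m\to Z'$ of $u$ has $u'\iota^{m-1}\notin{\cal I}$. Then $Z'\notin\C$, so $Z'$ lies in an outer tube. By \ref{into}(a) that tube contains $V_1$, so we may take $Z'=V_l$. By \ref{into}(b) we have $u'=\Phi(r)+u''$ with $u''\in{\cal I}$. As $u'\iota^{m-1}\notin{\cal I}$, the map $r$ is nonzero on the socle of $A/p^mA$, so it is injective. Therefore $m\leq l$ and $\Phi(r)=s\iota^{l-m}$ for an automorphism $s$ of $V_l$.

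By $(\dagger)$ we have $u''=e\iota^{l-m}$ for an endomorphism $e\in{\cal I}$ of $V_l$. Since $V_l\notin\C$, this endomorphism is not invertible. So $s+e$ is invertible, and $u'=(s+e)\iota^{l-m}$. The composition $Z\to V_l\xrightarrow{(s+e)^{-1}}V_l\to V_\infty$ is the required map $w$.
\end{proof}

\begin{theorem}\label{upper} If $R$ is tame then $\pgd(R)\leq 2$.
\end{theorem}
\begin{proof} Let $M\in\Mod R$. We define a continuous chain of pure submodules $M_\alpha$, starting with $M_0=0$. If $M/M_\alpha\notin\varinjlim\C$, then \ref{puresub} provides a nonzero pure submodule $M_{\alpha+1}/M_\alpha$ of $M/M_\alpha$ of countable dimension. At limit ordinals we take unions. Purity is preserved at each stage, as in the proof of \ref{filt}(b). The process stops at some $\delta$, and then $M/M_\delta\in\varinjlim\C$.

So $H_M$ has a continuous filtration whose factors are the $H_{M_{\alpha+1}/M_\alpha}$ for $\alpha<\delta$, followed by $H_{M/M_\delta}$. The former have projective dimension at most $1$. The last has projective dimension at most $2$, by \ref{limC}. Now apply Auslander's lemma.
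\end{proof}

\section{Families of indecomposable modules}\label{secfam}

Now $R$ is arbitrary. Let $n\geq 1$, let $A=k[x_1,\dots,x_n]_f$ with $f\neq0$, and let $K=k(x_1,\dots,x_n)$. {\bf Throughout this section $X$ is a family over $A$ such that $\Phi$ takes finite-dimensional indecomposable modules to indecomposable modules.}

Set $G=K\otimes_AX$. We shall bound $\ppd(G)$ from below by sending $G$ to a sheaf on projective space.

\subsection{The diagonal}

Let $X^\vee=\Hom_A(X,A)$, an $R$-$A$-bimodule, and let $W=X\otimes_RX^\vee$. This is a finitely generated module over $A\otimes_kA$. We write the action of $A$ through $X$ on the left and that through $X^\vee$ on the right. For a maximal ideal $\m$ of $A$, set
\[ W(\m)=W/W\m=X\otimes_R(X/\m X)^\ast. \]
This is a finitely generated left $A$-module. Adjunction gives an isomorphism, natural in the $A$-module $N$,
\begin{equation}\label{adj}
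\Hom_R(\Phi N,\Phi(A/\m))\simeq(N\otimes_AW(\m))^\ast.
\end{equation}

\begin{lemma}\label{socle} For each maximal ideal $\m$, some nonzero element of $W(\m)$ is annihilated by $\m$.
\end{lemma}
\begin{proof} Suppose not, and set $N=A\oplus W(\m)$. Then $\m$ is not an associated prime of $N$, so some $c\in\m$ is a non-zero-divisor on $N$. By the Artin--Rees lemma there is $j\geq1$ with $\m^jN\cap cN\subseteq c\m N$. Set
\[ E=A/(\m^j+c\m) \]
and let $e:A/\m\to E$ be given by $1\mapsto c$. Then $e\otimes N$ is injective. Indeed, if $cy=y_1+cy_2$ with $y_1\in\m^jN$ and $y_2\in\m N$, then $c(y-y_2)\in c\m N$, and so $y\in\m N$.

Thus both $e$ and $e\otimes W(\m)$ are injective. By (\ref{adj}) the identity map of $\Phi(A/\m)$ factors through $\Phi(e)$, so $\Phi(e)$ is a split monomorphism. It is not onto, since $e$ is not. Therefore $\Phi E$ is decomposable. But $E$ is a finite-dimensional local ring, so it is an indecomposable $A$-module. This contradicts our assumption on $X$.
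\end{proof}

The elements $d_i=x_i\otimes1-1\otimes x_i$ generate the kernel of multiplication $A\otimes_kA\to A$. They also generate a maximal ideal ${\mathfrak d}$ of $K\otimes_kA$, with residue field $K$.

\begin{lemma}\label{diagonal} Some nonzero element of $G\otimes_RX^\vee=K\otimes_AW$ is annihilated by ${\mathfrak d}$.
\end{lemma}
\begin{proof} Let $Z$ be the kernel of $d=(d_1,\dots,d_n):W\to W^n$. The two actions of $A$ agree on $Z$, and $Z$ is a finitely generated $A$-module. Since $K\otimes_AZ$ embeds in $K\otimes_AW$, it is enough to show that $Z$ is not torsion.

Suppose that it is. By generic freeness there is $0\neq g\in A$ such that, after inverting $1\otimes g$, the module $Z$ vanishes and the cokernel of $d$ is free as a right $A_g$-module. Choose a maximal ideal $\m=(x_1-a_1,\dots,x_n-a_n)$ with $g\notin\m$. Then $d$ induces an injective map $W(\m)\to W(\m)^n$. The components of this map are left multiplication by the $x_i-a_i$, and this contradicts \ref{socle}.
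\end{proof}

\subsection{The lower bound}

The next lemma, with its proof, is essentially due to Osofsky \cite{Oso}. We give the version which we need.

\begin{lemma}\label{osofsky} Let $m\geq0$, let $B=k[y_0,\dots,y_m]$ and let $S\subseteq B\setminus\{0\}$ be multiplicatively closed. Suppose that $S$ contains $y_0$ and, for each $i=1,\dots,m$, at least $\aleph_i$ of the forms $y_i-\lambda y_0$, $\lambda\in k$. Then $\pd_B(B_S)\geq m+1$.
\end{lemma}
\begin{proof} We use induction on $m$. If $m=0$ then $B_S$ is nonzero and divisible by $y_0$, so it is not projective.

Let $m\geq1$ and suppose that $\pd(B_S)\leq m$. By Eilenberg's trick, $B_S$ has a free resolution $F_\bullet$ of length $m$. Fix bases of its terms and put $\kappa=\aleph_{m-1}$. There are a multiplicatively closed set $T\subseteq S$ and a subcomplex $F'_\bullet$ with the following properties:
\begin{itemize}
\item $|T|\leq\kappa$, and $T$ contains $y_0$ and $\aleph_i$ forms $y_i-\lambda y_0$ for each $1\leq i<m$;
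\item each term of $F'_\bullet$ is spanned by at most $\kappa$ basis elements;
\item $F'_\bullet$ is a resolution of $B_T\leq B_S$.
\end{itemize}
To obtain them, enlarge $T$ and the sets of basis elements $\omega$ times. At each step, add the images under the differentials and the augmentation, and add preimages of the cycles and of $B_T$. The size stays at most $\kappa$ because $B$ is noetherian.

Now $F_\bullet/F'_\bullet$ is a free resolution, of length $m$, of $N=B_S/B_T$. Since $|T|<\aleph_m$, some $\ell=y_m-\lambda y_0\in S$ divides no element of $T$. Let $\overline T$ be the image of $T$ in $\overline B=B/\ell B=k[y_0,\dots,y_{m-1}]$. As $\ell$ is invertible on $B_S$ and $\pd_B(\overline B)=1$, we have
\[ {\rm Tor}_1^B(N,\overline B)\simeq B_T\otimes_B\overline B=\overline B_{\overline T},\qquad {\rm Tor}_j^B(N,\overline B)=0\quad(j\neq 1). \]
So the last differential of $(F_\bullet/F'_\bullet)\otimes_B\overline B$ is a split epimorphism. Splitting it off leaves a projective resolution of $\overline B_{\overline T}$ over $\overline B$, of length $m-1$. This contradicts the induction hypothesis.
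\end{proof}

\begin{theorem}\label{lower} If $|k|\geq\aleph_n$ then $\ppd(G)\geq n+1$.
\end{theorem}
\begin{proof} Let ${\mathbb P}={\rm Proj}\,B$, where $B=k[y_0,\dots,y_n]$. Regard $U={\rm Spec}\,A$ as an open subset of ${\mathbb P}$ by setting $x_i=y_i/y_0$. We work in the locally noetherian category of quasi-coherent sheaves on ${\mathbb P}$. Purity is meant in the categorical sense, so it is tested by morphisms from coherent sheaves. Let ${\cal K}$ be the constant sheaf of rational functions. It is injective, being the direct image of $K$ from the generic point.

The direct image on ${\mathbb P}$ of the sheaf $X^\vee$ on $U$ has a coherent subsheaf whose restriction to $U$ is $X^\vee$. Let ${\cal Y}$ be the sum of the translates of this subsheaf by a basis of $R$. Then ${\cal Y}$ is coherent, has a left action of $R$, and restricts to $X^\vee$. The functor $\Psi=-\otimes_R{\cal Y}$ commutes with direct limits and takes finite-dimensional modules to coherent sheaves. By \ref{transfer},
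\[ \ppd(\Psi G)\leq\ppd(G). \]

Since $K$ acts on $G$, we have $\Psi G=q_\ast{\cal W}$. Here $q:{\mathbb P}_K\to{\mathbb P}$ is the projection and ${\cal W}$ is a coherent sheaf whose sections over $U_K$ are $G\otimes_RX^\vee$. The ideal ${\mathfrak d}$ defines a $K$-rational point $\delta$ of $U_K$. It is therefore a closed point of ${\mathbb P}_K$, and it lies over the generic point of ${\mathbb P}$. By \ref{diagonal}, ${\cal W}$ has a nonzero section over $U_K$ which is annihilated by ${\mathfrak d}$. Extending this section by zero, we embed the skyscraper sheaf $K$ at $\delta$ in ${\cal W}$. Applying $q_\ast$, we embed ${\cal K}$ in $\Psi G$. So ${\cal K}$ is a direct summand of $\Psi G$, and $\ppd({\cal K})\leq\ppd(G)$.

Finally let $\C$ be the category of finite direct sums of the sheaves ${\cal O}(d)$, $d\in{\mathbb Z}$. The $\C$-modules are the graded $B$-modules, and $H^\C_{\cal K}=B_S$, where $S$ is the set of nonzero homogeneous elements. The sheaf ${\cal K}$ is the directed union of its subsheaves ${\cal O}(E)$, with $E$ an effective divisor, so ${\cal K}\in\varinjlim\C$. By \ref{induce} and \ref{osofsky}, $\ppd({\cal K})\geq\pd_B(B_S)\geq n+1$.
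\end{proof}

\section{The three representation types}\label{secmain}

\begin{theorem}\label{main} Let $R$ be a finite-dimensional algebra over an algebraically closed field of cardinality $\aleph_t$.

\noindent (a) If $R$ is of finite representation type, then $\pgd(R)=0$.

\noindent (b) If $R$ is tame and of infinite representation type, then $\pgd(R)=\min(2,t+1)$.

\noindent (c) If $R$ is wild, then $\pgd(R)=t+1$ for finite $t$, and $\pgd(R)=\infty$ otherwise.

\noindent In particular, if $t\geq2$ then $R$ is tame if and only if $\pgd(R)\leq2$.
\end{theorem}
\begin{proof} Part (a) and the case $t=0$ follow from the two classical results quoted at the start of the Introduction. So suppose that $t\geq1$.

In case (b), $\pgd(R)\leq2$ by \ref{upper}. By the second Brauer--Thrall theorem \cite{Bau}, \cite{Bon} there are infinitely many indecomposables of some dimension, so the set $I$ in \ref{CB} is not empty. Applying \ref{lower} to any $X_i$ gives $\pgd(R)\geq2$.

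In case (c) there is, for each $n\geq1$, a family over $k[x_1,\dots,x_n]$ which satisfies the assumption of Section \ref{secfam} (see Section \ref{secback}). So $\pgd(R)\geq n+1$ for every finite $n$ with $1\leq n\leq t$, by \ref{lower}. For finite $t$ we also have $\pgd(R)\leq t+1$.

The last statement follows by Drozd's theorem that every algebra is tame or wild \cite{Dro}.
\end{proof}

The restriction $t\geq2$ in the last statement cannot be dropped. For instance, over ${\mathbb C}$ every tame algebra of infinite type has pure global dimension $2$, and a wild algebra has the same value exactly if the continuum hypothesis holds.

\begin{cor}\label{perfect} Let $R$ be a finite-dimensional algebra over a perfect field $k$, and let $\overline R=R\otimes_k\overline k$. Then $\pgd(R)=\pgd(\overline R)$, and so is given by \ref{main}.
\end{cor}
\begin{proof} Each finite-dimensional $\overline R$-module is defined over a finite extension of $k$. So restriction to $R$ preserves pure-projective modules, as well as pure-exact sequences. Every $R$-module $M$ is a direct summand of the restriction of $M\otimes_k\overline k$. With \ref{transfer}, this gives $\pgd(R)\leq\pgd(\overline R)$.

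Suppose that $N=N'\otimes_{k'}\overline k$, where $k'/k$ is finite and $N'$ is an $R\otimes_kk'$-module. By separability $N$ is a direct summand of $N'\otimes_k\overline k$, so $\ppd_{\overline R}(N)\leq\ppd_R(N')$. Each module $G$ in \ref{lower} has this form, since it is given by finitely many matrices over $\overline k(x_1,\dots,x_n)$. This proves the reverse inequality when $k$ is uncountable and $\overline R$ has infinite type.

The same remark, applied to finite-dimensional $N$, shows that if $R$ has finite type then so has $\overline R$. This settles the remaining cases, in which $\pgd(\overline R)\leq1$.
\end{proof}

\begin{example} Let $\Gamma$ be a finite group and let $k$ have characteristic $p$. The representation type of $k\Gamma$ is known \cite{BD}, so \ref{main} gives its pure global dimension, an invariant studied in \cite{BG}. It is $0$ if the Sylow $p$-subgroups are cyclic. It is $\min(2,t+1)$ if $p=2$ and they are Klein four, dihedral, semidihedral or generalised quaternion. It is $t+1$ in all other cases.
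\end{example}

A morphism in a compactly generated triangulated category is {\bf phantom} if its composition with every morphism from a compact object is zero. Suppose that the restriction of every representable functor to the compact objects has projective dimension at most $2$. Then any composition of three phantom morphisms is zero, and every cohomological functor on the compact objects is the restriction of a representable functor; see \cite{Bel} and \cite[\S1]{CKN}.

\begin{cor} Let $R$ be tame and self-injective. In the stable module category of $R$, any composition of three phantom morphisms is zero. Every contravariant cohomological functor from $\underline{\rm mod}\mbox{-}R$ to abelian groups is isomorphic to $\underline{\rm Hom}(-,M)$ for some $M\in\Mod R$.
\end{cor}
\begin{proof} The compact objects form $\underline{\rm mod}\mbox{-}R$. The restriction of $\underline{\rm Hom}(-,M)$ to them is $H_M\otimes_{\fmod R}\underline{\rm mod}\mbox{-}R$. Since $H_M$ is flat, tensoring takes a projective resolution of $H_M$ to a projective resolution. So this restriction has projective dimension at most $2$, by \ref{upper}.
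\end{proof}

\section{Definable subcategories}\label{secdef}

We return to a tame algebra $R$ and the notation of Section \ref{sectame}.

\begin{theorem}\label{defble} Let $R$ be tame and let $\D$ be a definable subcategory of $\Mod R$.

\noindent (a) Suppose that $\D$ contains no generic module, and let $M\in\D$. Then each countable subset of $M$ lies in a pure submodule of countable dimension, and $\ppd(M)\leq1$.

\noindent (b) If $k$ is uncountable then each generic module has pure-projective dimension $2$. So, in that case, $\D$ contains a module of pure-projective dimension $2$ if and only if it contains a generic module.
\end{theorem}
\begin{proof} (a) For each $i\in I$ choose a pp-pair $\phi_i/\psi_i$ which is closed on $\D$ and open on $G_i$. Let ${\cal N}_i$ be the class of $A_i$-modules $N$ such that this pair is closed on $N\otimes_{A_i}X_i$. This class is closed under products, direct limits and direct summands, and it does not contain $k(x)$.

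We claim that there are only finitely many $\lambda$ for which ${\cal N}_i$ contains a nonzero $(x-\lambda)$-primary torsion module $N_\lambda$. Otherwise ${\cal N}_i$ would contain the nonzero module $\prod_\lambda N_\lambda/\bigoplus_\lambda N_\lambda$, which is a direct limit of products of the $N_\lambda$. Each nonzero element of $A_i$ acts bijectively on almost all $N_\lambda$, so this module is a vector space over $k(x)$. That would put $k(x)$ in ${\cal N}_i$.

Choose a core $\C$ which contains the tubes ${\cal T}(i,\lambda)$ for all these exceptional pairs $(i,\lambda)$, and also a free realisation of each $\phi_i$. By this choice, $\phi_i/\psi_i$ is open on all the modules $V_n$, $1\leq n\leq\infty$, of each outer tube ${\cal T}(i,\lambda)$.

We show that every $\C$-pure submodule $M'$ of $M$ is pure. Morphisms from a free realisation of $\phi_i$ to $M/M'$ lift to $M$. So every tuple in $\phi_i(M/M')$ is the image of one in $\phi_i(M)=\psi_i(M)$. Hence all the pairs $\phi_i/\psi_i$ are closed on $M/M'$, and therefore on its pure submodules. By \ref{puresub}, $M/M'\in\varinjlim\C$. So any morphism from a finite-dimensional module to $M/M'$ factors through an object of $\C$, and thus lifts to $M$. That is, $M'$ is pure.

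Both assertions now follow from \ref{filt}, the second by Auslander's lemma.

(b) The first statement follows from \ref{CB}, \ref{upper} and \ref{lower}, and the second then follows from (a).
\end{proof}

\subsection{Strictly atomic modules}

A module $M\in\D$ is {\bf strictly $\D$-atomic} if each tuple $\overline a$ from $M$ satisfies a pp formula $\phi$ with the following property: whenever $N\in\D$ and $\overline b\in\phi(N)$, some morphism $M\to N$ takes $\overline a$ to $\overline b$. We use three facts, for which see \cite[\S\S3,4]{PreAt}. Every finitely presented module has a strictly $\D$-atomic $\D$-preenvelope (Makkai \cite{Makk}). Strictly $\D$-atomic modules are closed under direct sums and pure submodules. If such a module $M$ is countably generated, then every pure epimorphism from a module in $\D$ to $M$ splits (Rothmaler \cite{Rot}).

\begin{cor}\label{atomic} Let $R$ be tame and let $\D$ be a definable subcategory with no generic module.

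\noindent (a) Each finite-dimensional module has a strictly $\D$-atomic $\D$-preenvelope of countable dimension.

\noindent (b) Each $M\in\D$ has a pure-exact presentation $0\to M_1\to M_0\to M\to0$ in which $M_0$ and $M_1$ are direct sums of strictly $\D$-atomic modules of countable dimension.
\end{cor}
\begin{proof} (a) Take any strictly $\D$-atomic preenvelope. By \ref{defble} its image lies in a pure submodule of countable dimension. The map to this submodule is again a strictly $\D$-atomic preenvelope.

(b) Take a pure epimorphism to $M$ from a direct sum of finite-dimensional modules, and factor it through preenvelopes as in (a). This gives a pure epimorphism $M_0\to M$ with $M_0$ of the required form. Its kernel $M_1$ is in $\D$ and is strictly $\D$-atomic.

Let $N\in\D$. Since $\D$ is closed under pure extensions, ${\rm Pext}^1(M_0,N)=0$. By \ref{defble}, ${\rm Pext}^2(M,N)=0$. Hence ${\rm Pext}^1(M_1,N)=0$. So a pure epimorphism $M_0'\to M_1$, constructed in the same way as $M_0\to M$, splits. By Kaplansky's theorem on summands of direct sums of countably generated modules, $M_1$ is a direct sum of modules of countable dimension. These are strictly $\D$-atomic because $M_1$ is.
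\end{proof}

\subsection{Modules of irrational slope}

Let $R$ be a tubular algebra, let $r$ be a positive irrational and let $\D_r$ be the definable category of modules of slope $r$; see \cite{HP} and \cite[\S6]{PreAt}.

\begin{cor} Every nonzero module in $\D_r$ has pure-projective dimension exactly $1$, although $\pgd(R)=2$ if $k$ is uncountable.
\end{cor}
\begin{proof} By \cite{HP}, each nonzero module in $\D_r$ generates $\D_r$ as a definable category, and the lattice of pp formulas of $\D_r$ has undefined width. The lattice of pp-definable subgroups of a generic module has finite length. So $\D_r$ contains no generic module, and \ref{defble}(a) applies. No nonzero module in $\D_r$ is pure-projective, because $\D_r$ contains no nonzero finite-dimensional module. The last assertion is \ref{main}(b).
\end{proof}

\section{Background from homological algebra and representation theory}\label{secback}

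\paragraph{Modules over a category}
A module over a skeletally small additive category $\C$ is a contravariant additive functor from $\C$ to abelian groups. The flat modules are the direct limits of representable ones. A direct limit of modules of flat dimension at most $d$ has flat dimension at most $d$. A countably presented flat module has projective dimension at most $1$ \cite{Jen}.

\paragraph{Auslander's lemma}
Suppose that a module is the union of a continuous well-ordered chain of submodules, starting at $0$, whose successive factors have projective dimension at most $n$. Then the module has projective dimension at most $n$ \cite{Aus55}.

\paragraph{Purity}
Let ${\cal G}$ be a locally finitely presented Grothendieck category, with subcategory ${\cal E}$ of finitely presented objects. The functor $M\mapsto H_M$ is an equivalence between ${\cal G}$ and the category of flat ${\cal E}$-modules \cite{CB94}. A short exact sequence is {\bf pure-exact} if its image under this functor is exact. Equivalently, it is a direct limit of split exact sequences. An object $M$ is {\bf pure-projective} if $H_M$ is projective. So $\ppd(M)=\pd(H_M)$ and ${\rm Pext}^n(M,N)={\rm Ext}^n(H_M,H_N)$.

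The pure global dimension is the supremum of the numbers $\ppd(M)$, and also of the pure-injective dimensions. An $R$-module of countable dimension is the union of a sequence of finite-dimensional submodules, so it has pure-projective dimension at most $1$.

\paragraph{Direct limit closures}
Let $\C$ be a full additive subcategory of $\fmod R$. The class $\varinjlim\C$ of direct limits of modules in $\C$ is closed under direct sums and direct limits. A module $M$ belongs to it exactly if every morphism from a finite-dimensional module to $M$ factors through an object of $\C$ \cite{Len}.

\paragraph{Wild algebras and generic modules}
The algebra $R$ is {\bf wild} if there is a $k\langle u,v\rangle$-$R$-bimodule, free of finite rank on the left, whose tensor functor preserves indecomposability and reflects isomorphism on finite-dimensional modules. For each $n$ there is a well-known full exact embedding of $\Mod k[x_1,\dots,x_n]$ in $\Mod k\langle u,v\rangle$, given by a bimodule which is free of finite rank over the polynomial ring. Composing the two functors gives, for wild $R$, a family over $k[x_1,\dots,x_n]$ as in Section \ref{secfam}.

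A module is {\bf generic} if it is indecomposable, infinite-dimensional and of finite length over its endomorphism ring.

\paragraph{Pp formulas and definable subcategories}
A pp formula $\phi$ is an existentially quantified finite system of homogeneous linear equations. Its solution set $\phi(M)$ is functorial in $M$ and commutes with products and direct limits. It has a {\bf free realisation}: a finite-dimensional module $C$ with a tuple $\overline c$ such that $\phi(M)=\{g\overline c:g\in\Hom(C,M)\}$ for all $M$. A morphism is a pure embedding exactly if it reflects all pp formulas.

A pair $\phi/\psi$, with $\psi$ implying $\phi$, is {\bf closed} on $M$ if $\phi(M)=\psi(M)$, and {\bf open} on $M$ otherwise. A {\bf definable subcategory} consists of the modules on which a given set of pairs is closed. It is closed under products, direct limits, pure submodules and pure extensions. For all of this see \cite{PreNBK}.

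\end{document}
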